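\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Limits of embedded minimal hypersurfaces without small handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study embedded minimal hypersurfaces of $\RR^{n+1}$ in which every cycle bounds
inside a proportionally larger ball, as it does in a minimal disk. For sequences with
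locally bounded area, we show that curvature can blow up only on a rectifiable set of
dimension $n-4$, and hence nowhere in $\RR^4$. Neither stability nor an index bound is
assumed. The proof applies to stationary integral varifolds of any multiplicity whose
supports are topological manifolds with the same property. It gives a regularity
theorem for them in which codimension four is optimal. In particular, a stationary
integral $2$-varifold in $\RR^3$ supported on a topological surface is smooth. We also
deduce that volume and injectivity radius control the curvature of embedded minimal
hypersurfaces in a closed $4$-manifold.
\end{abstract}
\maketitle

\section{Introduction}

Consider properly embedded minimal hypersurfaces $M_i$ in an open set
$U\subset\RR^{n+1}$, $n\ge2$. Along a subsequence, their curvatures blow up on a closed
set $K$ and are locally bounded elsewhere. What does the topology of the $M_i$ say about
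$K$ and about the limit? For disks in a $3$-manifold, this is the question studied by
Hoffman and White \cite{HW}. Two theorems underlie the subject. If the areas of the
disks are locally bounded, then $K$ is empty, by Schoen and Simon \cite{SS2}. (For fixed
genus, see \cite{CS,An,Wh1}.) If they are not, then $K$ lies in a curve, by Colding and
Minicozzi \cite{CM}.

To our knowledge, even the first of these theorems has had no counterpart for $n\ge3$.
The known compactness theorems assume stability \cite{SS1,Wi}, bounded index \cite{Sh},
or bounds on curvature integrals \cite{An}. Fixing the topological type is not enough:
Hsiang \cite{Hs} found embedded minimal $3$-spheres in $S^4$ with bounded volume and
unbounded curvature.

A minimal disk, however, is topologically trivial at every scale, because of the convex
hull property. That condition makes sense in all dimensions. Throughout, homology is
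singular homology with $\ZZ_2$ coefficients, and $B(p,r)$ is the open ball in
$\RR^{n+1}$.

\begin{definition}[$\lambda$-acyclic]
Let $\lambda\ge1$. A set $M\subset U$ is {\bf $\lambda$-acyclic in $U$} if, whenever
$B(p,\lambda r)\subset U$ and $1\le k\le n-1$, every $k$-cycle in $M\cap B(p,r)$ bounds
in $M\cap B(p,\lambda r)$.
\end{definition}

Nothing is required for $k=0$, so different sheets of $M$ may be arbitrarily close
together. Properly embedded minimal disks in $\RR^3$ are $1$-acyclic. We prove

\begin{theorem}\label{main}
Let $M_i$ be properly embedded minimal hypersurfaces in $U\subset\RR^{n+1}$ that are
$\lambda$-acyclic in $U$ and have uniformly bounded area on each compact subset of $U$.
After passing to a subsequence, there are a relatively closed set $K\subset U$ and a
properly embedded minimal hypersurface $M$ of $U\setminus K$ such that
\begin{enumerate}[\upshape 1.]
\item Away from $K$, the $M_i$ converge smoothly to $M$ with finite multiplicity.
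\item $K$ is exactly the set where the curvatures of the $M_i$ blow up.
\item $K$ is empty if $n\le3$, and discrete if $n=4$. For $n\ge 4$ it is countably
$(n-4)$-rectifiable, with locally finite $(n-4)$-dimensional measure.
\item On each compact subset of $U$, the second fundamental forms of the $M_i$ are
uniformly bounded in weak $L^4$.
\end{enumerate}
\end{theorem}

The proof never uses smoothness of the $M_i$, so it also yields a regularity theorem.

\begin{theorem}\label{regularity}
Let $V$ be a stationary integral $n$-varifold in $U\subset\RR^{n+1}$ whose support is a
topological $n$-manifold and is $\lambda$-acyclic in $U$. If $n\le3$, then $V$ is
smooth. If $n\ge4$, then $V$ is smooth outside a relatively closed, countably
$(n-4)$-rectifiable set of locally finite $(n-4)$-dimensional measure.
\end{theorem}

Here ``smooth'' means locally a constant multiple of a smooth embedded minimal
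hypersurface. An $L$-bi-Lipschitz image of $\RR^n$ is $(2L^2+1)$-acyclic. In the same
way, the theorem applies locally to every support that has bi-Lipschitz charts.

The dimension $n-4$ in Theorem~\ref{regularity} is optimal. The cone over one of
Hsiang's spheres, multiplied by $\RR^{n-4}$, is a bi-Lipschitz image of $\RR^n$. Its
singular set has dimension $n-4$, and its curvature is not locally in $L^4$. A pair of
crossing hyperplanes shows that the support has to be a manifold. Shrinking catenoids
and Scherk towers show that Theorem~\ref{main} fails without acyclicity, and shrinking
helicoids, multiplied by $\RR^{n-2}$, show that it fails without the area bound.

We give two consequences in which acyclicity is not mentioned.

\begin{corollary}\label{surfaces}
A stationary integral $2$-varifold in an open subset of $\RR^3$ is smooth if and only
if its support is a topological surface without boundary.
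\end{corollary}

\begin{corollary}\label{four}
Let $N$ be a closed Riemannian $4$-manifold, and let $\Lambda,\iota>0$. The closed
embedded minimal hypersurfaces in $N$ with volume at most $\Lambda$ and injectivity
radius at least $\iota$ have uniformly bounded second fundamental forms.
\end{corollary}

Corollary~\ref{surfaces} is an interior analogue of White's boundary regularity
theorem, quoted in \cite[Section~2]{HW}. Corollary~\ref{four} is an analogue of the
Choi--Schoen compactness theorem \cite{CS}, one dimension higher.

\setcounter{subsection}{5}
\subsection{What is new, and what is borrowed}
\begin{enumerate}[1.]
\item The central result is a sheeting theorem near a hyperplane of arbitrary
multiplicity (Theorem~\ref{sheeting}). Allard's theorem \cite{All} is the case of
multiplicity one. For higher multiplicity, the theorems of Schoen--Simon \cite{SS1} and
Wickramasekera \cite{Wi} require stability. Becker-Kahn, Minter and Wickramasekera
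\cite{BMW} treat multiplicity two without stability, under a structural hypothesis of
a different kind. For general stationary integral varifolds, the optimal bound on the
dimension of the singular set is $n-1$ \cite{O}. We do not use that result.

\item The overall plan comes from \cite{SS1,Wi}: prove a sheeting theorem by induction
on multiplicity, exclude unions of half-hyperplanes, and then stratify. The
harmonicity of the average height goes back to Almgren \cite{Alm2}. The splitting of a
varifold in a thin cylinder also appears in \cite{BDF}. Building chains one skeleton at
a time is a standard device of quantitative topology \cite{Se}. The passage to
rectifiability and weak $L^4$ bounds follows \cite{CN,NV}. The new step is the
replacement for stability: a cycle that runs along one sheet and misses another, even
in a single microscopic cylinder, disconnects the hypersurface at unit scale.

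\item Topological hypotheses have recently been used to obtain half-space and
properness theorems in $\RR^4$ \cite{AM,AMT}; the properness theorem assumes a
curvature bound. Here the curvature bound is the conclusion. Our constants do depend on
the area, and we do not prove a higher-dimensional version of the Colding--Minicozzi
theory of sequences with unbounded area.
\end{enumerate}

\subsection{Plan of the sections}
Section~\ref{prelim} introduces the classes of varifolds that we use.
Sections~\ref{flat1} and~\ref{flat2} prove the sheeting theorem. Section~\ref{cones}
shows that a nonflat cone arising in a limit is translation invariant in at most $n-4$
directions. Theorems~\ref{main} and~\ref{regularity} are proved in Section~\ref{size},
and the two corollaries in Section~\ref{low}. The Appendix contains the facts about
chains that we need.

\section{Acyclic varifolds}\label{prelim}

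We write points of $\RR^{n+1}$ as $(x,z)$ with $x\in\RR^n$, and let $P=\{z=0\}$. Let
$D(x,r)$ be the open ball in $\RR^n$ and let $C(x,r)=D(x,r)\times\RR$. When $x=0$ we
write $D_r$ and $C_r$. The volume of $D_1$ is $\omega$. The supports of varifolds $V$
and $V_i$ are always denoted by $M$ and $M_i$. A varifold is {\bf planar} if it is a
positive integer multiple of a hyperplane.

We use freely the monotonicity formula, the constancy theorem, and Allard's compactness
theorem for stationary integral varifolds \cite{All,Si}. By monotonicity, the density
is at least $1$ on the support, and varifold convergence implies local Hausdorff
convergence of supports. We also use the following standard facts.
\begin{enumerate}[\upshape (F1)]
\item Let $V_i$ be stationary integral varifolds in $C_r$ with bounded masses, and
suppose $\sup_{M_i}|z|\to0$. Then a subsequence converges to $q|P|$ for an integer
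$q\ge0$. If all the $M_i$ meet a fixed smaller cylinder, then $q\ge1$.

\item Suppose $f$ is $C^2$ and $\tr_TD^2f\ge0$ for every hyperplane $T$. Then $f|M$
obeys the weak maximum principle, and
\[
f_+(p)\le \frac1{\omega r^n}\int_{B(p,r)}f_+\,d\|V\|
\]
for $p\in M$ and $B(p,r)$ in the domain of $V$ \cite{Wh2}, \cite[\S17]{Si}.

\item If $M$ lies on one side of a smooth minimal hypersurface and touches it at $p$,
then $M$ contains that hypersurface near $p$ \cite{SW}.
\end{enumerate}

\begin{definition}
Let $\VV_\lambda(U)$ be the class of stationary integral $n$-varifolds in $U$ whose
supports are (possibly empty) topological $n$-manifolds and are $\lambda$-acyclic in
$U$. Let $\LL_\lambda(U)$ be the class of limits in $U$ of sequences
$V_i\in\VV_\lambda(U_i)$, where each compact subset of $U$ lies in all but finitely
many $U_i$.
\end{definition}

By a diagonal argument, $\LL_\lambda$ is closed under limits. In particular, all
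tangent cones of members of $\LL_\lambda(U)$ belong to $\LL_\lambda(\RR^{n+1})$.

\begin{lemma}\label{restrict}
Let $V\in\VV_\lambda(U)$.
\begin{enumerate}[\upshape 1.]
\item If $U'\subset U$ is open and $X$ is a union of components of $M\cap U'$, then the
restriction of $V$ to $X$ belongs to $\VV_\lambda(U')$.
\item If $U=B(0,3r)$ and $M\subset\{|z|\le r/2\}$, then the restriction of $V$ to
$M\cap C_r$ belongs to $\VV_\lambda(C_r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $M$ is locally connected, $X$ is open and closed in $M\cap U'$. Thus the
restriction is stationary. If a cycle in $X$ bounds a chain in $M\cap U'$, then it
bounds the part of that chain lying in $X$. For Statement~2, note that $M\cap C_r$ is
relatively closed in $C_r$. Moreover, if $B(p,s)$ meets $M$ and
$B(p,\lambda s)\subset C_r$, then $B(p,\lambda s)\subset B(0,3r)$.
\end{proof}

\begin{definition}
We say that $M$ is {\bf sheeted over} an open set $\Omega\subset\RR^n$ if
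$M\cap(\Omega\times\RR)$ is a finite disjoint union of graphs of smooth solutions
$u:\Omega\to\RR$ of the minimal surface equation with $|Du|\le1$.
\end{definition}

If $M$ is sheeted over a neighborhood of each point of a ball, then it is sheeted over
the ball, since the local sheets are ordered by height.

\section{Smooth convergence near a hyperplane I. Separation or decay}\label{flat1}

\begin{theorem}[Sheeting theorem]\label{sheeting}
For each integer $Q\ge0$ there is an $\eta=\eta(n,\lambda,Q)>0$ with the following
property. If $V\in\VV_\lambda(C_2)$, $M\subset\{|z|\le\eta\}$, and
$\|V\|(C_2)\le(Q+\frac12)\,\omega2^n$, then $M$ is sheeted over $D_1$.
\end{theorem}

The proof is by induction on $Q$. For $Q=0$, (F1) shows that $M\cap C_1$ is empty if
$\eta$ is small. Until the proof is completed in Section~\ref{flat2}, \emph{we fix
$Q\ge1$ and assume the theorem for $Q-1$}. Applied in small cylinders, this assumption
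gives:
\begin{equation}\label{induction}
\parbox{0.83\textwidth}{If $V_i\in\VV_\lambda(C_r)$, $\sup_{M_i}|z|\to0$, and
$V_i\to q|P|$ with $q\le Q-1$, then for each $s<r$, $M_i$ is sheeted over $D_s$ for all
large $i$.}
\end{equation}

\begin{lemma}\label{dichotomy}
There is an $\eta_1>0$ such that the following hold whenever $V\in\VV_\lambda(C_4)$,
$M\subset\{|z|\le\eta_1\}$, and $\|V\|(C_4)\le(Q+\frac12)\,\omega4^n$.
\begin{enumerate}[\upshape 1.]
\item If $M$ meets $C_3$, then it meets $C(y,\frac12)$ for every $y\in D_3$.
\item Either $M\cap C_3$ lies in a single component of $M$, or $M$ is sheeted over
$D_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement~1 follows from (F1). Suppose Statement~2 fails for a sequence $V_i$ with
$\sup_{M_i}|z|\to0$. Let $X_i$ be a component of $M_i$ that meets $C_3$. Then
$X_i'=M_i\setminus X_i$ also meets $C_3$. By Lemma~\ref{restrict} and (F1), the
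restrictions of $V_i$ to $X_i$ and $X_i'$ subconverge to $q|P|$ and $q'|P|$, where
$q,q'\ge1$ and $q+q'\le Q$. By \eqref{induction}, both $X_i$ and $X_i'$ are sheeted
over $D_2$ for large $i$. Hence so is $M_i$, a contradiction.
\end{proof}

Let $R=8\lambda+10$. The next proposition is the main step of the paper.

\begin{proposition}\label{key}
Suppose that $V_i\in\VV_\lambda(C_R)$ converge to $q|P|$ with $1\le q\le Q$, and that
$M_i\subset\{|z|\le\eps_i\}$, where $0<\eps_i\to0$. After passing to a subsequence, one
of the following holds:
\begin{enumerate}[\upshape (a)]
\item Each $M_i$ is sheeted over $D_{1/2}$.
\item There is a harmonic function $h$ on $D_9$ with $|h|\le1$ such that
\[
\sup_{M_i\cap C_1}|z/\eps_i-h(x)|\to0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{induction} we may assume $q=Q$. We pass to subsequences freely, and usually
omit the index $i$. Let $\mu=\|V\|$ and $w=z/\eps$. Let $\nu$ be a unit normal to the
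approximate tangent plane of $V$, and let $\tau=|\nabla^Vz|$. Thus $\tau$ is the length
of the horizontal part of $\nu$.

The masses of the cylinders $C(x,1)$ tend to $Q\omega$, uniformly for $x\in D_{R-2}$.
By monotonicity,
\begin{equation}\label{mass}
\mu(C(x,s))\le(Q+o(1))\,\omega\,(s^2+\eps^2)^{n/2}
\qquad(x\in D_{R-2},\ s\le\tfrac12).
\end{equation}
Stationarity, applied to $z\phi(x)^2e_z$ for a cutoff function $\phi$, gives
\begin{equation}\label{tilt}
\int_{C_9}\tau^2\,d\mu\le C\eps^2 .
\end{equation}

\smallskip\noindent
{\bf Step 1: The average height.}
Since $|w|\le1$, the projections to $\RR^n$ of the measures $w\mu$ converge weakly to
$Qh\,dx$ for some $h$ with $|h|\le1$. For $\phi\in C_c^\infty(D_9)$,
\[
\ddiv_V(zD\phi-\phi e_z)=z\big(\Delta\phi-D^2\phi(\nu,\nu)\big),
\]
and $|D^2\phi(\nu,\nu)|\le C\tau^2$. Hence $\int w\,\Delta\phi\,d\mu\to0$ by
\eqref{tilt}, so $h$ is harmonic in $D_9$.

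Let $E=\{(x,z):3<|x|<6\}$. Suppose first that $\int_E(w-h)^2d\mu\to0$. Choose
$C_0\ge\sup_{D_7}|D^2h|$ and let
\[
f=\pm(z-\eps h(x))+C_0\eps z^2 .
\]
For a hyperplane $T$ with unit normal $\nu$,
\[
\tr_TD^2f=\pm\eps D^2h(\nu,\nu)+2C_0\eps\tau^2\ge0\quad\text{in }C_7 .
\]
Since $\int_Ef_+\,d\mu=o(\eps)$, the inequality in (F2) gives $f\le o(\eps)$ on
$M\cap\{4\le|x|\le5\}$. The maximum principle gives the same bound on $M\cap C_4$.
Using both signs, we obtain (b).

From now on we assume that
\begin{equation}\label{variance}
\int_E(w-h)^2\,d\mu\ge\sigma>0\quad\text{for all }i,
\end{equation}
and we prove (a).

\smallskip\noindent
{\bf Step 2: A microscopic cylinder with two sheets.}
We find points $x_i$ with $2\le|x_i|\le7$ such that
\begin{equation}\label{window}
\parbox{0.83\textwidth}{for each $L<\infty$ and all large $i$, $M_i$ is sheeted over
$D(x_i,L\eps_i)$ and has at least two sheets there.}
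\end{equation}

Let $\phi\ge0$ be a smooth radial function supported in $D_1$ with integral $1$, and
let $\phi_x(y)=\eps^{-n}\phi((y-x)/\eps)$. For $x\in D_8$, define
\[
a(x)=\int w\,\phi_x\,d\mu,\qquad b(x)=\int\phi_x\,d\mu,\qquad
v(x)=\int(w-h(x))^2\phi_x\,d\mu .
\]
These functions are uniformly bounded, by \eqref{mass}. For $g=w$ or $g=1$, and
$j\le n$, stationarity applied to $g\phi_xe_j$ gives
\[
\frac{\partial}{\partial x_j}\int g\,\phi_x\,d\mu
=\int\big(\phi_x\,\nabla^Vg\cdot e_j-g\,(D\phi_x\cdot\nu)\,\nu_j\big)\,d\mu .
\]
Integrating in $x$ and using \eqref{tilt}, we get
\[
\int_{D_8}(|Da|+|Db|)\,dx\le\frac C\eps\int_{C_9}(\tau+\tau^2)\,d\mu\le C .
\]
So $a$ and $b$ converge in $L^1(D_8)$ to their weak limits, which are $Qh$ and $Q$.

By \eqref{variance}, Fubini's theorem and the continuity of $h$, the integral of $v$
over $D_7\setminus D_2$ is at least $\sigma/2$ for large $i$. Since $v$ is bounded,
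there is a $\sigma'>0$ such that $v\ge\sigma'$ on a subset of $D_7\setminus D_2$ of
measure at least $\sigma'$. Finally, let
\[
e(x)=\eps^{-n}\int_{C(x,\,\eps^{1-1/n})}\tau^2\,d\mu .
\]
Then $\int_{D_7}e\,dx\le C\eps$, by \eqref{tilt}. We can therefore choose
$x_i\in D_7\setminus D_2$ so that $h(x_i)$ tends to a limit $h_0$ and
\[
v(x_i)\ge\sigma',\qquad a(x_i)\to Qh_0,\qquad b(x_i)\to Q,\qquad e(x_i)\to0 .
\]

Translate $V_i$ by $-(x_i,0)$ and dilate by $1/\eps_i$. By \eqref{mass}, the resulting
varifolds converge to a stationary integral varifold $V'$ in $\RR^{n+1}$ that is
supported in $\{|z|\le1\}$. Since $e(x_i)\to0$, the tangent planes of $V'$ are
horizontal. Stationarity for horizontal vectorfields then says that $\|V'\|$ is
invariant under horizontal translations. Being integral, $V'$ is a finite sum of
distinct hyperplanes $\{z=c_j\}$ with positive integer multiplicities $q_j$. By the
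choice of $x_i$,
\[
\sum q_j=Q,\qquad\sum q_jc_j=Qh_0,\qquad\sum q_j(c_j-h_0)^2\ge\sigma' .
\]
Thus there are at least two hyperplanes, and each $q_j$ is at most $Q-1$. In any fixed
cylinder, the rescaled $M_i$ splits into closed pieces, one near each hyperplane.
Applying Lemma~\ref{restrict} and \eqref{induction} to each piece proves
\eqref{window}.

\smallskip\noindent
{\bf Step 3: A cycle that follows the lowest sheet.}
Let $t=k\eps$, where $k\ge\max\{2,1/\eta_1\}$ is a constant so large that \eqref{mass}
gives
\[
\mu(C(x,4t))\le(Q+\tfrac12)\,\omega(4t)^n\qquad(x\in D_{R-2})
\]
for large $i$. Lemma~\ref{dichotomy}, rescaled, now applies in each cylinder $C(x,4t)$
to $M$ and to any union of components of $M\cap C(x,4t)$. Repeated use of its first
statement shows the following.
\begin{equation}\label{spread}
\parbox{0.83\textwidth}{Let $\Omega\subset D_R$ be open, and let $I\subset D_{R-2}$ be
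a segment whose $4t$-neighborhood lies in $\Omega$. If a component of
$M\cap(\Omega\times\RR)$ meets $C(y,t/2)$ for one $y\in I$, then it does so for every
$y\in I$.}
\end{equation}
In particular, $M$ meets $C(y,t/2)$ for every $y\in D_{R-2}$.

Let $\Rr$ be the open set of $x\in D_{R-2}$ such that $M$ is sheeted, with at least one
sheet, over a neighborhood of $x$. The height $u$ of the lowest sheet is a smooth
function on $\Rr$. By the second statement of Lemma~\ref{dichotomy},
\begin{equation}\label{connected}
\parbox{0.83\textwidth}{if $x\in D_{R-2}\setminus\Rr$, then any two points of
$M\cap C(x,3t)$ are joined by a path in $M\cap C(x,4t)$.}
\end{equation}

Let $\rho=|x_i|$ and let $S\subset P$ be the sphere $\partial D_\rho$. Choose a
triangulation $T$ of $S$ whose simplices have diameter at most $t$. Let $T_0$ consist
of the closed simplices contained in $\Rr$, and map $T_0$ into $M$ by
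$y\mapsto(y,u(y))$. Every vertex is within distance $t$ of $M$. Every edge outside
$T_0$ contains a point to which \eqref{connected} applies. So Lemma~\ref{lift} extends
the map to a chain map, and the sum of the top simplices of $T$ is sent to an
$(n-1)$-cycle $Z$ in $M$. Its support satisfies
\[
|Z|\subset\{\rho-ct<|x|<\rho+ct\},
\]
where $c=c(n,\lambda)\ge1$ is the constant in that lemma.

By \eqref{window}, $M$ is sheeted over $D(x_i,12ct)$ with at least two sheets. Hence
every simplex within distance $10ct$ of $x_i$ belongs to $T_0$. Over
$\Omega_0=D(x_i,8ct)$, the cycle $Z$ is therefore the graph of $u|S$, counted once. Let
$G$ be the lowest sheet over $\Omega_0$, and let $G'$ be another sheet. Then $|Z|$
divides $G$ into an inner part and an outer part, and it does not meet $G'$.

\smallskip\noindent
{\bf Step 4: The filling disconnects $M$.}
Since $|Z|\subset B(0,8)$, we have $Z=\partial W$ for a chain $W$ in
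$M\cap B(0,8\lambda)$. Let $\theta:M\setminus|Z|\to\ZZ_2$ be the local degree of $W$
(see the Appendix). It is locally constant, it vanishes outside $B(0,8\lambda)$, and it
takes different values on the two parts of $G$.

Let $y^\pm$ be the points on the ray through $x_i$ with $|y^\pm|=\rho\pm6ct$. Consider
the point of $G$, or of $G'$, above $y^+$. By \eqref{spread}, applied along that ray,
its component in $M\cap\{|x|>\rho+ct\}$ contains points outside $B(0,8\lambda)$. Hence
$\theta=0$ on $G'$ and on the outer part of $G$. Consequently $\theta=1$ on the inner
part of $G$.

It follows that the points of $G$ and $G'$ above $y^-$ lie in different components of
$M\cap C_{\rho-ct}$. By \eqref{spread}, both components meet $C_{t/2}$. Since
$\rho-ct>1$, the set $M\cap C_{3/4}$ does not lie in a single component of $M\cap C_1$.
Lemma~\ref{dichotomy}, applied at scale $1/4$, now gives (a).
\end{proof}

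\section{Smooth convergence near a hyperplane II. Proof of the sheeting theorem}
\label{flat2}

\begin{lemma}\label{decay}
There are constants $\eps_0>0$, $\vartheta\in(0,1)$ and $C$ with the following
property. Suppose that $V\in\VV_\lambda(B(p,r))$, that $p\in M$, and that
$\|V\|(B(p,r))\le(Q+\frac12)\,\omega r^n$. Suppose also that $M$ lies within distance
$\eps r$ of a hyperplane $\Pi$ through $p$, where $0<\eps\le\eps_0$. Then one of the
following holds:
\begin{enumerate}[\upshape (a)]
\item $M$ is smooth near $p$, and $T_pM$ makes an angle at most $C\eps$ with $\Pi$.
\item $M\cap B(p,\vartheta r)$ lies within distance $\frac12\eps\vartheta r$ of a
hyperplane through $p$ that makes an angle at most $C\eps$ with $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $p=0$, $r=3R$ and $\Pi=P$. Choose $C_1=C_1(n)\ge1$ so that
$|Dh|+|D^2h|\le C_1$ on $D_1$ for every harmonic function $h$ on $D_9$ with $|h|\le1$.
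Choose it also so that $|Du(0)|\le C_1\sup|u|$ for every solution of the minimal
surface equation on $D_{1/2}$ with $|Du|\le1$. Let $C=3RC_1$, $s=1/(4C)$ and
$\vartheta=s/(3R)$.

If no $\eps_0$ works, there are counterexamples $V_i$ with $\eps_i\to0$. By
Lemma~\ref{restrict} and (F1), Proposition~\ref{key} applies to a subsequence of their
restrictions to $C_R$, with heights $3R\eps_i$. Its first alternative gives (a). In its
second alternative, $h(0)=0$ because $0\in M_i$. Thus on $M_i\cap B(0,s)$,
\[
|z-3R\eps_i\,Dh(0)\cdot x|\le3R\eps_i(C_1s^2+o(1))\le\tfrac12\eps_is
\]
for large $i$. This is (b). In either case we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sheeting}]
Let $\eps=8\eta$ and let $p\in M\cap C_{3/2}$. If $\eta$ is small, then by (F1) the
hypotheses of Lemma~\ref{decay} hold in $B(p,\frac14)$, with $\Pi$ horizontal. By
monotonicity, the mass hypothesis holds in all smaller concentric balls. So we can
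iterate the lemma, halving $\eps$ each time. There are two possible outcomes, where
$C'$ depends only on $n$, $\lambda$ and $Q$.
\begin{enumerate}[\upshape (I)]
\item Alternative (a) occurs at some stage. Then $M$ is smooth near $p$, and its
tangent plane makes an angle at most $C'\eps$ with $P$.
\item Alternative (b) occurs at every stage. Then the hyperplanes converge to a
hyperplane making an angle at most $C'\eps$ with $P$, and it contains the support of
every tangent cone at $p$. Also
\begin{equation}\label{cone}
|z(p')-z(p)|\le C'\eps\,|p'-p|\qquad\text{for all }p'\in M\cap B(p,\tfrac14).
\end{equation}
\end{enumerate}
We take $\eta$ so small that $C'\eps\le1/10$. In both cases, by the constancy theorem,
each tangent cone at $p$ is planar and has slope less than $1$.

Let $X$ be any nonempty union of components of $M\cap C_{3/2}$. Its projection is
relatively closed in $D_{3/2}$. If the projection were a proper subset, some open ball
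in its complement would touch it at a point of $D_{3/2}$. At a point of $X$ above that
point, the tangent cones would lie in a vertical halfspace, which is impossible. So $X$
projects onto $D_{3/2}$.

Let $u(x)=\min\{z:(x,z)\in X\}$. This function is lower semicontinuous, and we claim
that it is continuous. Let $p=(x,u(x))$. In case (I), $X$ contains a smooth graph
through $p$, so $u$ is upper semicontinuous at $x$. In case (II), all points of $X$
above a small neighborhood of $x$ lie in $B(p,\frac14)$, and continuity follows from
\eqref{cone}.

The graph $G$ of $u$ is closed in $M\cap C_{3/2}$. By invariance of domain, it is also
open. Hence $G$ is a component, and it is the support of a stationary varifold. Given a
closed ball in $D_{3/2}$, let $\tilde u$ solve the minimal surface equation there with
the same boundary values as $u$. By (F3), $u-\tilde u$ has neither a positive maximum
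nor a negative minimum. So $u=\tilde u$. Thus $u$ is a smooth solution, and $|Du|\le1$.

Now remove $G$ from $X$ and repeat, starting from $X=M\cap C_{3/2}$. Each graph has
mass at least $\omega$, so the process ends.
\end{proof}

\begin{corollary}\label{smoothconv}
Suppose that members $V_i$ of $\LL_\lambda$ converge to $V$ near a point $p\in M$, and
that some tangent cone to $V$ at $p$ is planar. Then in a neighborhood of $p$, the
varifold $V$ is smooth, the $V_i$ are smooth for large $i$, and $M_i$ converges
smoothly to $M$.
\end{corollary}

\begin{proof}
Let $Q$ be the multiplicity of the cone. After a similarity that takes $p$ to $0$, we
may assume that $M\cap B(0,7)\subset\{|z|<\eta/2\}$, where $\eta\le1$, and that the
mass of $V$ in the closure of $C_2\cap B(0,6)$ is less than
$(Q+\frac12)\,\omega2^n$. Lemma~\ref{restrict} and Theorem~\ref{sheeting} then apply to
every member of $\VV_\lambda$ sufficiently close to $V$. The resulting sheets satisfy
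uniform interior estimates, and two limits of disjoint sheets are disjoint or equal. So
the conclusion passes to the $V_i$ and to $V$.
\end{proof}

Suppose that $H$ is a connected, two-sided, relatively compact open subset of the
smooth part of $M$. For large $i$, the part of $M_i$ near $H$ is then a finite covering
of $H$ whose sheets are ordered. It is thus a disjoint union of normal graphs, which we
call the {\bf sheets over $H$}.

\section{Necessary conditions for a cone to appear as a limit}\label{cones}

\begin{theorem}\label{nocones}
Let $V\in\LL_\lambda(\RR^{n+1})$ be a nonzero cone that is invariant under translations
along a subspace $L$ of dimension at least $n-3$. Then $V$ is planar.
\end{theorem}

\begin{proof}
Choose $V_i\in\VV_\lambda$ converging to $V$. If $\dim L=n$, there is nothing to prove.

\smallskip\noindent
{\bf Case 1: $\dim L=n-1$.}
Then $V$ is a finite sum of half-hyperplanes bounded by $L$, with integer
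multiplicities. We call these the pages. If the assertion is false, choose a nonplanar
example $V$ of least density; this is possible because the densities are multiples of
$1/2$. By stationarity, $V$ has at least three distinct pages $H_1,H_2,H_3$.

\begin{claim}
Fix $y\in L$ and $s>0$. For all large $i$, the set $M_i\cap B(y,s/2)$ lies in a single
component of $M_i\cap B(y,s)$.
\end{claim}

Suppose not. Along a subsequence, $M_i\cap B(y,s)$ splits into two disjoint unions of
components, $X_i'$ and $X_i''$, that both meet $B(y,s/2)$. The restrictions of $V_i$ to
them subconverge to nonzero varifolds $V',V''\in\LL_\lambda(B(y,s))$ whose sum is $V$.
By the constancy theorem, $V'$ and $V''$ have constant multiplicity on each page. So
they agree with their tangent cones at $y$. Those cones have smaller density than $V$,
and hence are planar. The two hyperplanes contain $L$, and they are distinct because
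$V$ is not planar. By Corollary~\ref{smoothconv}, $X_i'$ and $X_i''$ converge smoothly
near $y$ to transverse hyperplanes. They must then intersect, which proves the claim.

Let $c$ be the constant in Lemma~\ref{lift}, and fix $t>0$ so that
$\delta=(c+3)t\le1/10$. Let $H_j(s)$ be the set of points of $H_j\cap B(0,2\lambda+2)$
at distance greater than $s$ from $L$. For large $i$, choose a sheet $G_j\subset M_i$
over $H_j(t/2)$, for $j=1,2,3$.

The set $S=(H_1\cup H_2)\cap\partial B(0,1)$ is an $(n-1)$-sphere. Choose a
triangulation $T$ of $S$ whose simplices have diameter at most $t$. Let $T_0$ consist
of the simplices at distance at least $t$ from $L$, and lift $T_0$ to $G_1\cup G_2$.
For large $i$, every vertex is within distance $t$ of $M_i$. An edge outside $T_0$
comes within distance $t$ of some $y\in L$. The claim, with $s=8t$, gives the
hypothesis of Lemma~\ref{lift} for that edge. There are only finitely many edges, so
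for large $i$ the lemma produces an $(n-1)$-cycle $Z$ in $M_i$ within distance $ct$ of
$S$.

The images of the simplices outside $T_0$ lie within distance $(c+2)t$ of $L$.
Therefore the part of $Z$ in $G_1$ above $H_1(\delta)$ is the graph over
$S\cap H_1(\delta)$, counted once. Also $Z$ misses the part of $G_3$ above
$H_3(\delta)$.

Write $Z=\partial W$ with $W$ in $M_i\cap B(0,2\lambda)$, and let $\theta$ be the local
degree of $W$. Both $H_3(\delta)$ and $H_1(\delta)\setminus\overline{B(0,1)}$ are
connected and contain points well outside $B(0,2\lambda)$. So $\theta=0$ on the
corresponding parts of $G_3$ and $G_1$. Hence $\theta=1$ on the part of $G_1$ above
$H_1(\delta)\cap B(0,1)$. Thus $\theta$ takes both values on $M_i\cap B(0,\frac14)$.
But $|Z|$ misses $B(0,\frac12)$, so this contradicts the claim for $y=0$ and
$s=\frac12$.

\smallskip\noindent
{\bf Case 2: $\dim L=n-2$.}
At a point of $M\setminus L$, every tangent cone has one more direction of translation
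invariance, so it is planar by Case~1. By Corollary~\ref{smoothconv}, $V$ is smooth
away from $L$. Its cross-section meets $S^2$ in a disjoint union of great circles,
which must be a single circle.

\smallskip\noindent
{\bf Case 3: $\dim L=n-3$.}
In the same way, Case~2 shows that $V$ is smooth away from $L$ and that the convergence
is smooth there. Write $\RR^{n+1}=\RR^4\times L$. The link of the cross-section of $M$
is a closed embedded minimal surface $\Sigma\subset S^3$. It is two-sided, and it is
connected by Frankel's theorem. If it has genus zero, then it is an equator
\cite{Alm1}, and we are done. Otherwise $\Sigma$ contains smooth simple closed curves
$a$ and $b$ that meet transversely at exactly one point.

Let $r=1/(8\lambda)$, and let $t>0$ be small. For large $i$, choose a sheet
$G\subset M_i$ over
\[
\{(s\xi,y):\ \xi\in\Sigma,\ t/2<s<2,\ y\in L,\ |y|<2\}.
\]
We lift chains in this region to $G$ without changing notation. The loop
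$\alpha=ra\times\{0\}$ lies in $B(0,2r)$, so it bounds in $O=M_i\cap B(0,\frac12)$.

Let $Y$ be the closed unit ball of $L$, which is a point if $n=3$. Triangulate $Y$ by
simplices of diameter at most $t$. By induction on $\dim\sigma$, we choose for each
simplex $\sigma$ a chain $F(\sigma)$ in $M_i$ with
\[
\partial F(\sigma)=tb\times\sigma+F(\partial\sigma).
\]
The right side is a cycle of dimension $\dim\sigma+1$, which is between $1$ and $n-2$.
So acyclicity provides $F(\sigma)$. As in Lemma~\ref{lift}, we can take $F(\sigma)$ to
lie within distance $c't$ of $\{0\}\times\sigma$, where $c'=c'(n,\lambda)\ge1$. We
choose $t$ at the outset so that $c't<r/2$.

Let $[t,1]b$ denote the annulus $\{s\xi:t\le s\le1,\ \xi\in b\}$, and consider the
$(n-1)$-chain
\[
\beta=[t,1]b\times Y+F(Y).
\]
Its boundary is $b\times Y+[t,1]b\times\partial Y+F(\partial Y)$, which misses
$B(0,\frac12)$. So $\beta$ is a locally finite cycle in the manifold $O$. The loop
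$\alpha$ misses $F(Y)$, and it crosses $[t,1]b\times Y$ exactly once, transversely in
$G$. The Poincar\'e dual of $\beta$ in $H^1(O;\ZZ_2)$ therefore takes the value $1$ on
$\alpha$. This is impossible, since $\alpha$ bounds in $O$.
\end{proof}

\section{The size of the curvature blow-up set}\label{size}

For $p\in M$, let $r_V(p)$ be the supremum of the $r\le1$ such that $V$ is smooth in
$B(p,r)$ with $|A|\le1/r$ there. At singular points, let $r_V(p)=0$.

\begin{theorem}\label{estimate}
Let $V\in\LL_\lambda(B(0,2))$ have mass at most $\Lambda$. There is a
$C=C(n,\lambda,\Lambda)$ such that
\begin{enumerate}[\upshape 1.]
\item If $n\le3$, then $V$ is smooth, and $|A|\le C$ in $B(0,1)$.
\item If $n\ge4$, then for each $r\in(0,1)$, the set
\[
\{p\in M\cap B(0,\tfrac12):r_V(p)<r\}
\]
can be covered by at most $Cr^{4-n}$ balls of radius $r$. The singular set of $V$ is
countably $(n-4)$-rectifiable.
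\end{enumerate}
\end{theorem}

We need the following theorem of Naber and Valtorta. Say that $B(p,s)$ is
$(k,\eps)$-symmetric if, after it is translated and dilated to the unit ball, $V$ is
$\eps$-close there to a cone invariant along a $k$-dimensional subspace. Closeness
refers to a fixed metric for varifold convergence. Let $S^k_{\eps,r}$ be the set of
$p\in M\cap B(0,1)$ such that no ball $B(p,s)$ with $r\le s<1$ is
$(k+1,\eps)$-symmetric.

\begin{theorem}[{\cite[Theorems 1.3 and 1.5]{NV}}]\label{nv}
Let $V$ be a stationary integral varifold in $B(0,2)\subset\RR^{n+1}$ with mass at most
$\Lambda$. The part in $B(0,1)$ of the $r$-neighborhood of $S^k_{\eps,r}$ has volume at
most $C(n,\Lambda,\eps)\,r^{n+1-k}$. The set of points at which no tangent cone is
invariant along a $(k+1)$-dimensional subspace is countably $k$-rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{estimate}]
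Suppose that $n\le3$. By Theorem~\ref{nocones}, all tangent cones of members of
$\LL_\lambda$ are planar. By Corollary~\ref{smoothconv}, these varifolds are smooth,
and varifold convergence among them is smooth. The curvature bound follows by
compactness.

Suppose that $n\ge4$. We claim that there is an $\eps=\eps(n,\lambda,\Lambda)\in(0,1)$
such that $r_V(p)\ge\eps s$ whenever $p\in M\cap B(0,1)$, $s<1$, and $B(p,s)$ is
$(n-3,\eps)$-symmetric. If not, rescale a sequence of counterexamples with $\eps\to0$
to the unit ball. Their masses are bounded, by monotonicity. A subsequence converges to
a member of $\LL_\lambda(B(0,1))$ that agrees with its tangent cone at $0$, and that
cone is invariant in $n-3$ directions. It is planar by Theorem~\ref{nocones}. By
Corollary~\ref{smoothconv}, the convergence is smooth near $0$, a contradiction.

Hence $\{r_V<\eps r\}\cap B(0,\frac12)\subset S^{n-4}_{\eps,r}$. For $r<\frac12$,
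Theorem~\ref{nv} shows that an $r$-separated subset of this set has at most
$Cr^{5}/r^{n+1}$ points. After changing $C$, we obtain the covering estimate. At a
singular point no tangent cone is planar, so none is invariant in $n-3$ directions.
Rectifiability thus follows from Theorem~\ref{nv}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{regularity}]
Since $\VV_\lambda\subset\LL_\lambda$, Theorem~\ref{regularity} follows by applying
Theorem~\ref{estimate} in small balls.

In the setting of Theorem~\ref{main}, a subsequence converges to some
$V\in\LL_\lambda(U)$. Let $K$ be its singular set and $M$ its smooth part. Statement~1
is Corollary~\ref{smoothconv}, and Statement~3 follows from Theorem~\ref{estimate}. A
limit of embedded minimal hypersurfaces with bounded area and bounded curvature is
smooth. So the curvatures blow up at every point of $K$, along every subsequence. This
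proves Statement~2. Finally, a ball of radius $r$ about a point of a fixed compact set
contains area at most $Cr^n$. By Theorem~\ref{estimate}, the part of $M_i$ in that
compact set where $|A|>1/r$ has area at most $Cr^4$. This is Statement~4.
\end{proof}

\section{The low-dimensional cases}\label{low}

\begin{proof}[Proof of Corollary~\ref{surfaces}]
One direction is trivial. For the other, let $p\in M$, and choose an open disk
$\Delta\subset M$ containing $p$. Choose a ball $U$ about $p$, inside the domain of
$V$, with $M\cap U\subset\Delta$. By Theorem~\ref{regularity}, it suffices to show that
$M\cap U$ is $1$-acyclic in $U$.

Let $Z$ be a $1$-cycle in $M\cap B$, where $B=B(p',s)\subset U$. Write $Z=\partial W$
with $W$ in $\Delta$, and let $\theta$ be the local degree of $W$. The set
$X=\{\theta=1\}$ is a union of components of $M\setminus|Z|$, and it has compact
closure in $M$. The restriction of $V$ to $X$ is stationary in $\RR^3\setminus|Z|$. By
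(F2), applied to the squared distance from $p'$, we have $X\subset B$. Thus $\theta$
vanishes on $M\setminus B$. By Lemma~\ref{degree}, $Z$ bounds in $M\cap B$.
\end{proof}

\begin{theorem}\label{bernstein}
Let $M$ be a connected, properly embedded minimal hypersurface in $\RR^4$ such that
$M\cap B(p,r)$ has volume at most $\Lambda r^3$ for all $p$ and $r$. If $M$ is
$\lambda$-acyclic for some $\lambda$, or if $M$ has infinite injectivity radius, then
$M$ is a hyperplane.
\end{theorem}

\begin{proof}
If $M$ is $\lambda$-acyclic, then Theorem~\ref{estimate}, rescaled, gives
$|A(p)|\le C/r$ for every $r$. So $M$ is flat.

Suppose that the injectivity radius is infinite. Then intrinsic balls are contractible.
An intrinsic ball $\mathcal B$ of radius $s$ satisfies
$3\operatorname{vol}(\mathcal B)\le s\operatorname{area}(\partial\mathcal B)$, by the
divergence theorem for the position vector. Integrating in $s$ gives
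$\operatorname{vol}(\mathcal B)\ge\omega s^3$.

Let $X$ be a component of $M\cap B(p,r)$, and fix $p_0\in X$. If $X$ contains a point
at intrinsic distance at least $2kr$ from $p_0$, then it contains points at distances
$0,2r,\dots,2kr$ from $p_0$. The intrinsic balls of radius $r$ about these points are
disjoint and lie in $B(p,2r)$. Hence $(k+1)\,\omega\le8\Lambda$. So $X$ lies in an
intrinsic ball about $p_0$ of radius $C(\Lambda)r$. That ball is contractible and lies
in $B(p,(C(\Lambda)+1)r)$. Thus $M$ is $(C(\Lambda)+1)$-acyclic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{four}]
Suppose that $M_i$ satisfy the hypotheses and that $\max|A|\to\infty$. Dilate about a
point of maximal curvature so that the maximum becomes $1$. By monotonicity, the
dilated hypersurfaces have uniformly bounded volume ratios. A subsequence therefore
converges smoothly, with finite multiplicity, to a properly embedded minimal
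hypersurface in $\RR^4$ with cubic volume growth and $|A(0)|=1$. Let $M$ be its
component through the origin.

Since $M$ is two-sided, each intrinsic ball in $M$ lifts to a graph in the dilated
$M_i$, and the induced metrics converge smoothly. The injectivity radii of the dilated
$M_i$ tend to infinity. Hence every geodesic segment in $M$ is minimizing: otherwise,
nearby geodesic segments in the graphs would fail to minimize. So $M$ has infinite
injectivity radius. By Theorem~\ref{bernstein} it is flat, a contradiction.
\end{proof}

\appendix
\section{Chains in acyclic manifolds}

\begin{lemma}\label{lift}
There is a $c=c(n,\lambda)\ge1$ with the following property. Let $M$ be
$\lambda$-acyclic in $U$. Let $T$ be a finite simplicial complex of dimension at most
$n-1$, topologically embedded in $\RR^{n+1}$. Suppose that its simplices have diameter
at most $t$ and that its $ct$-neighborhood lies in $U$. Let $T_0$ be a subcomplex, and
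let $f:T_0\to M$ be continuous with $|f(y)-y|\le t$. Suppose that
\begin{enumerate}[\upshape 1.]
\item each vertex outside $T_0$ is within distance $t$ of a point of $M$;
\item for each edge $e$ outside $T_0$, any two points of $M$ within distance $t$ of the
endpoints of $e$ are joined by a path in $M$ within distance $10t$ of $e$.
\end{enumerate}
Then there is a chain map $F$ from the simplicial chains of $T$ to the singular chains
of $M$ that agrees with $f$ on $T_0$, and such that each $F(\sigma)$ lies at distance
less than $ct$ from $\sigma$.
\end{lemma}

\begin{proof}
Order the vertices, and let $F(\sigma)=f\circ\sigma$ for $\sigma$ in $T_0$. The
hypotheses define $F$ on the remaining vertices and edges. Let $c_1=10$ and
$c_k=\lambda(c_{k-1}+2)$. Suppose that $F$ has been defined on simplices of dimension
less than $k$, where $2\le k\le n-1$, and that it moves each of them by at most
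$c_{k-1}t$. Let $\sigma$ be a $k$-simplex outside $T_0$, and let $y\in\sigma$. Then
$F(\partial\sigma)$ is a $(k-1)$-cycle in $M\cap B(y,(c_{k-1}+2)t)$. It therefore
bounds a chain $F(\sigma)$ in $M\cap B(y,c_kt)$. We may take $c=c_n$.
\end{proof}

Let $W$ be a singular $n$-chain in a topological $n$-manifold $M$, and let
$Z=\partial W$. For $p\in M\setminus|Z|$, the {\bf local degree} $\theta(p)$ is the
class of $W$ in $H_n(M,M\setminus\{p\})=\ZZ_2$.

\begin{lemma}\label{degree}
\begin{enumerate}[\upshape 1.]
\item $\theta$ is locally constant on $M\setminus|Z|$, and it vanishes off $|W|$.
\item Suppose that near some point, $M$ is smooth and $Z$ is a triangulated smooth
hypersurface of $M$, counted once. Then $\theta$ takes different values on its two
sides.
\item If $O\subset M$ is open, $|Z|\subset O$, and $\theta=0$ on $M\setminus O$, then
$Z$ bounds in $O$.
\end{enumerate}
\end{lemma}

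\begin{proof}
Statement~1 is immediate from the definition. For a path with endpoints $p$ and $p'$
outside $|Z|$, the sum $\theta(p)+\theta(p')$ is the mod $2$ intersection number of the
path with $Z$. This gives Statement~2. Since $M\setminus O$ is closed, a class in
$H_n(M,O)$ is determined by its local degrees at the points of $M\setminus O$
\cite[Theorem VI.7.8]{Br}. So in Statement~3, the class of $W$ in $H_n(M,O)$ vanishes,
and hence so does its boundary in $H_{n-1}(O)$.
\end{proof}

\end{document}
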